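\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\eps}{\epsilon}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\loss}{\mathsf{loss}}
\newcommand{\bid}[1]{\langle #1\rangle}

\title{A Trilemma in Multi-Unit Auctions:\\ There Is No Truthful FPTAS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A multi-unit auction divides $m$ identical items among bidders with private valuations. Without incentives, welfare maximization has a fully polynomial-time approximation scheme (FPTAS). An FPTAS also exists if the bidders are strategic but single-minded, or if truthfulness is required only in expectation. For richer bids and universal truthfulness, the known schemes take time exponential in $1/\eps$. Dobzinski and Nisan showed that VCG-based mechanisms cannot give an FPTAS for $k$-minded bidders, and left the case of general mechanisms open.

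We prove that no deterministic truthful FPTAS exists unless $\mathsf P=\mathsf{NP}$, even when every bidder is two-minded. For general valuations, we also rule out randomization: a universally truthful $(1-\eps)$-approximation for two bidders needs $2^{\Omega(\eps^{-1/5})}$ bits of communication in the worst case. This separates universal truthfulness from truthfulness in expectation in unrestricted multi-unit auctions. It also yields a trilemma: universal truthfulness, fully polynomial approximation, and general valuations are compatible in pairs, but not all together.
\end{abstract}

\section{Introduction}
Multi-unit auctions are a basic test case for algorithmic mechanism design~\cite{Nis15}. A seller has $m$ identical items and wants to maximize the total value obtained by $n$ bidders. The supply is large, so an efficient mechanism must run in time polynomial in $\log m$. The VCG mechanism is truthful, but it must solve a knapsack-type problem exactly. The standard knapsack FPTAS is efficient, but it is not truthful.

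Several works have reconciled the two requirements in part. Briest, Krysta, and V\"ocking~\cite{BKV05} gave a deterministic truthful FPTAS for \emph{single-minded} bidders, who name one quantity and one value. For \emph{$k$-minded} bidders, who name $k$ alternatives, Dobzinski and Nisan~\cite{DN10} gave a deterministic truthful scheme with running time $(nk)^{O(1/\eps)}$ times a polynomial. For general valuations, Dobzinski and Dughmi~\cite{DD09} gave an FPTAS that is \emph{truthful in expectation}. V\"ocking~\cite{Voc12} then gave a scheme that is \emph{universally truthful}, meaning truthful for every outcome of its coins. That scheme is not fully polynomial.

These results leave two questions.
\begin{itemize}
\item \emph{Does the deterministic FPTAS extend beyond single-minded bidders?} Dobzinski and Nisan~\cite{DN10} ruled this out for VCG-based mechanisms, unless $\mathsf P=\mathsf{NP}$. In their open questions (Section 1.3), they suggest that it is impossible in general. The obstacle is that truthful near-optimal mechanisms need not be VCG-based~\cite{DN11}.
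\item \emph{Can a universally truthful mechanism match the FPTAS that is truthful in expectation?} A negative answer was known for a restricted problem in which the mechanism must allocate all items or none~\cite{DD09}. V\"ocking's scheme shows that removing this restriction adds a great deal of power.
\end{itemize}

\subsection{Our Results and Contributions}
We answer both questions in the negative. We assume nothing about the form of the mechanism. It may leave items unsold, favor some bidders, and depend on the unit in which values are measured.

\paragraph{A second bid precludes a deterministic FPTAS.}
Our first result shows that the FPTAS of~\cite{BKV05} does not extend even to $k=2$. For unrestricted $k$, it also shows that the exponent $O(1/\eps)$ in~\cite{DN10} is optimal.

\begin{theorem}[No deterministic truthful FPTAS]\label{thm:det}
Unless $\mathsf P=\mathsf{NP}$, there is no deterministic truthful FPTAS for two-minded bidders. Under the Exponential Time Hypothesis (ETH), no deterministic truthful scheme for $k$-minded bidders, with $k$ unrestricted, runs in time $N^{o(1/\eps)}$ on inputs of length $N$.
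\end{theorem}

\paragraph{A trilemma among UT, FP, and GV.}
Our second result is unconditional. It concerns universal truthfulness (UT), fully polynomial approximation (FP), and general valuations (GV).

\begin{theorem}[Trilemma among UT, FP, and GV]\label{thm:tri}
Each pair of the properties UT, FP, and GV is achievable, but the three together are not. With two bidders and general valuations, a universally truthful $(1-\eps)$-approximation needs $2^{\Omega(\eps^{-1/5})}$ bits of worst-case communication, even when $m$ and all values have $O(\eps^{-1/5})$ bits. Conversely, $(1/\eps)^{O(1/\eps)}\cdot\mathrm{polylog}(mV)$ bits suffice for two bidders with values at most $V$.
\end{theorem}

Here cost is measured in the worst case over inputs and coins. The lower bound does not cover mechanisms whose cost is bounded only in expectation.

\paragraph{The approach.}
Our method resembles the one behind the trilemma of Li, Shi, and Zhang~\cite{LSZ26} for automated market makers. In their proof, a weak efficiency property forces inelastic orders to be filled. With one trader held in place this way, incentive compatibility gives a marginal condition for the other. The two traders' conditions must hold at the same outcome, which determines the mechanism on a small family of inputs. A report from outside that family then gives the contradiction.

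In our setting the approximation guarantee forces inelastic bids to be filled, and we again play two bidders' marginal conditions against each other. We have no pricing curve to differentiate, and the guarantee by itself fixes prices only to precision about $\eps$. Our main step is to carry the two conditions across many scales, which makes the prices exponentially precise. Suitable reports then force the mechanism to solve a hard problem exactly.

\subsection{Additional Related Work}
\paragraph{Characterizations.}
Following Roberts~\cite{Rob79}, Lavi, Mu'alem, and Nisan~\cite{LMN03} proved hardness for deterministic two-bidder mechanisms that always allocate every item. Dobzinski and Nisan~\cite{DN11} replaced this assumption by scale invariance. Their work is the closest to Section~\ref{sec:det}. From it we take the ideas of studying prices through the approximation guarantee and of testing with two-step bids. These results imply neither of our theorems: two $k$-minded bidders can be handled optimally in polynomial time, and a deterministic component of a randomized mechanism need not have any approximation guarantee.

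\paragraph{Communication and menus.}
The last step of Section~\ref{sec:ut} counts menus, following Dobzinski's taxation complexity framework~\cite{Dob16}. That framework has given separations for heterogeneous items~\cite{AKSW20,RTWZ24}. Other lower bounds~\cite{DRV22,Qiu26} require dominant strategies in the interactive protocol, which we do not. Our hard distribution hides a location by adding noise on a binary tree, a device from differential privacy~\cite{DNPR10,CSS11}.

\section{Model}
\subsection{Auction Preliminaries}
\paragraph{Valuations.}
A valuation is a nondecreasing function $v:\{0,\dots,m\}\to\mathbb Z_{\ge0}$ with $v(0)=0$. A $k$-minded bid lists at most $k$ pairs of a quantity and a value. Its value for $q$ items is the largest value listed with a quantity at most $q$, or $0$ if there is none.

\paragraph{Mechanisms.}
A mechanism gives each bidder $i$ a bundle of $q_i$ items, where $\sum_iq_i\le m$, and charges payments. Its welfare is $\sum_iv_i(q_i)$. We write $\OPT$ for the optimal welfare, and $\loss$ for $\OPT$ minus the mechanism's welfare. The mechanism is a $(1-\eps)$-approximation if $\mathbb E[\loss]\le\eps\cdot\OPT$ on every input.

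\paragraph{Communication.}
In a deterministic two-bidder protocol, each bidder knows only her own valuation, and the transcript determines the allocation. The inputs that produce a given transcript form a product set. A protocol that sends at most $C$ bits has at most $2^C$ transcripts. Our lower bounds do not require the payments to be computed.

\subsection{Strategy Space}
A bidder may report any valuation in the domain. A deterministic mechanism is \emph{truthful} if, whatever the others report, a true report maximizes her value minus her payment. We use the following standard consequence.

\begin{fact}[Taxation principle]\label{fact:menu}
Fix the reports of everyone except bidder $i$. There is a nondecreasing \emph{menu} $P_i:\{0,\dots,m\}\to[0,\infty]$ with $P_i(0)=0$ such that, on every report $v$, she receives a bundle maximizing $v(q)-P_i(q)$.
\end{fact}
\begin{proof}
By truthfulness, each obtainable bundle $q$ has a single payment $p(q)$. Shift these payments so that their minimum is $0$. Let $P_i(q)$ be the minimum of $p(q')$ over obtainable $q'\ge q$. If $q'$ attains this minimum and $v$ receives $q_0$, then
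\[v(q)-P_i(q)\le v(q')-p(q')\le v(q_0)-p(q_0)\le v(q_0)-P_i(q_0).\qedhere\]
\end{proof}
From now on, utility means $v(q)-P_i(q)$. The bundle received has nonnegative utility.

\subsection{Desirable Properties of an Approximation Scheme}
A \emph{scheme} provides a $(1-\eps)$-approximation for every $\eps>0$.

\begin{definition}[Universal truthfulness (UT)]
Each mechanism of the scheme is a distribution over deterministic truthful mechanisms.
\end{definition}
\begin{definition}[Fully polynomial approximation (FP)]
The worst-case running time is polynomial in $n$, $\log m$, $1/\eps$, the bit length of the values, and the number of listed pairs if bids are explicit. Such a scheme is an FPTAS.
\end{definition}
\begin{definition}[General valuations (GV)]
The scheme accepts all valuations, and accesses them by querying the bidders.
\end{definition}

\section{Impossibility Results}
Throughout, $O(\cdot)$ hides only absolute constants, and $a=b\pm c$ means $|a-b|\le c$.

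\subsection{Deterministic Truthfulness + FP + Two-Minded Bids $\Longrightarrow$ Impossible}\label{sec:det}
An instance of \emph{multiple-choice knapsack} has several classes of options, a capacity $B$, and a target $p^*$. Each option has a size and a profit, and all numbers are positive integers. The question is whether at most one option per class can be chosen with total size at most $B$ and total profit at least $p^*$. Ordinary knapsack has one option per class.

\begin{theorem}\label{thm:reduction}
Multiple-choice knapsack with $n-1$ classes of at most $k-1$ options each can be solved in polynomial time, given an oracle for the allocation rule of any deterministic truthful $(1-\frac1{400n})$-approximation for $n$ bidders who are $k$-minded. Here $n,k\ge2$.
\end{theorem}

The case $k=2$ gives the first part of Theorem~\ref{thm:det}. For the second part, consider $d$-SUM: choose one integer from each of $d$ lists so that the sum is zero. P\u{a}tra\c{s}cu and Williams~\cite{PW10} showed that under ETH this cannot be solved in time $N^{o(d)}$ for $N$ numbers of $O(d\log N)$ bits. If the numbers lie in $[-A,A]$, add $2dA$ to each and use the result as both size and profit. With $B=p^*=2d^2A$, this is an equivalent multiple-choice knapsack instance. Theorem~\ref{thm:reduction} solves it using $1/\eps=400(d+1)$.

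\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Fix $m\ge n$ and put $\eps=1/(400n)$. For an integer $\tau\ge128$, a \emph{$\tau$-configuration} $c=(x,t)$ is a profile of single-minded bids with demands $x_i\ge1$ and values $t_i\in[\tau,10\tau]$, where $\sum_ix_i\le m$. Write $S=\sum_it_i$.

Bidder $i$ is \emph{served} if she receives at least $x_i$ items, and she \emph{sweeps} if she receives all $m$. For $u\ge s$, her bid $\bid{s,u}$ offers $s$ for $x_i$ items or $u$ for $m$ items. Her single-minded bid is $\bid{t_i,t_i}$. The approximation guarantee implies:
\begin{quote}
$(*)$ If every bidder $i$ bids $\bid{s_i,u_i}$ with $s_i\in[\tau-1,10\tau+1]$, then either everyone is served, or some bidder with $u_i>s_i$ sweeps.
\end{quote}
Otherwise the welfare would be at most $\sum_is_i-(\tau-1)<(1-\eps)\sum_is_i$.

Let $P_i$ be bidder $i$'s menu at $c$. Her \emph{indifference point} between being served and sweeping is
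\[W_i(c)=t_i+P_i(m)-P_i(x_i).\]

\begin{lemma}\label{lem:basic}
Suppose that bidder $i$ alone switches to $\bid{t_i,u}$. If she sweeps then $u\ge W_i(c)$, and otherwise $u\le W_i(c)$. Moreover, $W_i(c)=S\pm\tau/20$.
\end{lemma}
\begin{proof}
With $u=\lfloor S/(1-\eps)\rfloor+1$ she must sweep, since any other outcome has welfare at most $S$. In particular, her prices are finite. If she does not sweep with some bid $u$, then she is served by $(*)$. The first assertion now follows from Fact~\ref{fact:menu}. With $u=\lceil(1-\eps)S\rceil-1\ge t_i$ she cannot sweep. Since $\eps S\le\tau/40$, both of these values of $u$ are within $\tau/20$ of $S$.
\end{proof}

Thus binary search on $u$ computes $W_i(c)$ to within $1$. The next lemma says that two bidders' indifference points move together, up to an error that does not grow with $\tau$.

\begin{lemma}\label{lem:agree}
Let $c,c'$ be $\tau$-configurations that differ only in the bids of two bidders $i\ne j$. If $W_i(c)>W_i(c')+6$, then $W_j(c)\ge W_j(c')-6$.
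\end{lemma}

We postpone its proof, which uses only $(*)$ and Lemma~\ref{lem:basic}, to the end. When the demands and all values other than $a=t_i$ and $b=t_j$ are fixed, we denote a configuration by $(a,b)$. A bidder's menu does not depend on her own bid, so we can write
\[W_i(a,b)=a+\phi(b),\qquad W_j(a,b)=b+\psi(a).\]

\begin{lemma}\label{lem:lip}
The following hold for $\tau$-configurations.
\begin{enumerate}
\item[(a)] Changing one value by $1$ changes each $W_i$ by at most $20$.
\item[(b)] If $c,c'$ differ only in the bids of $i$ and $j$, and all their values lie in $[2\tau,9\tau]$, then
\[|W_i(c)-W_i(c')|\le20\,|W_j(c)-W_j(c')|+166.\]
\end{enumerate}
\end{lemma}
\begin{proof}
(a) This is clear for $i$'s own value. For $j\neq i$, suppose that $\phi(b')-\phi(b)>20$ with $|b'-b|=1$. Then $W_i(a,b')>W_i(a+14,b)+6$ for every $a\in[\tau,10\tau-14]$. Lemma~\ref{lem:agree} gives $\psi(a+14)-\psi(a)\le7$. Over $\lfloor\tau/2\rfloor$ consecutive steps starting at $a=\tau$, the function $\psi$ therefore grows by at most $7\lfloor\tau/2\rfloor$. By Lemma~\ref{lem:basic} it grows by at least $14\lfloor\tau/2\rfloor-\tau/10$, a contradiction.

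(b) Let $g=|W_j(c)-W_j(c')|$. If $g>\tau/2$, then Lemma~\ref{lem:basic} bounds the left side by $g+\tau/5\le2g$. Otherwise, raise $t_j$ in $c$ by $\lceil g\rceil+7\le\tau$ to obtain $c^+$. Then $W_j(c^+)>W_j(c')+6$. By Lemma~\ref{lem:agree} and part (a),
\[W_i(c')\le W_i(c^+)+6\le W_i(c)+20(g+8)+6.\]
Exchanging $c$ and $c'$ gives the other direction.
\end{proof}

Next we show that the effect of raising $j$'s value hardly depends on the starting point. Let $e_j$ be the $j$-th unit vector.

\begin{lemma}\label{lem:inc}
Let $(x,t)$ and $(x',t')$ differ only in the bids of $i\ne j$. Let $d\ge0$, and suppose that $t$, $t'$, $t+de_j$, and $t'+de_j$ lie in $[3\tau,6\tau]^n$. Then
\[W_i(x,t+de_j)-W_i(x,t)=W_i(x',t'+de_j)-W_i(x',t')\pm O(1).\]
\end{lemma}
\begin{proof}
First fix one demand vector, and take $b,b+d,b',b'+d\in[2\tau,7\tau]$. Put $a=3\tau$ and $h=\lfloor\phi(b+d)-\phi(b)\rfloor$. Since $d\le3\tau$, Lemma~\ref{lem:basic} gives $a+h\in[2\tau,7\tau]$.

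The configurations $(a,b+d)$ and $(a+h,b)$ have the same $W_i$ up to $1$. By Lemma~\ref{lem:lip}(b), they have the same $W_j$ up to $O(1)$. That is, $\psi(a+h)-\psi(a)=d\pm O(1)$. Hence $(a,b'+d)$ and $(a+h,b')$ also have the same $W_j$ up to $O(1)$. Applying Lemma~\ref{lem:lip}(b) again,
\begin{equation}\label{eq:shift}
\phi(b'+d)-\phi(b')=\phi(b+d)-\phi(b)\pm O(1).
\end{equation}

Now let $\phi,\psi$ belong to $x$, and let $\tilde\phi,\tilde\psi$ belong to $x'$. Put $s=\lfloor\psi(a)-\tilde\psi(a)\rfloor$, so that $|s|\le\tau/10+1$. For $b\in[3\tau,6\tau]$, compare $(a,b)$ under $x$ with $(a,b+s)$ under $x'$. These have the same $W_j$ up to $1$, so $\phi(b)=\tilde\phi(b+s)\pm O(1)$. Use this at $b=t_j$ and at $b=t_j+d$, and then apply \eqref{eq:shift} to $\tilde\phi$.
\end{proof}

Let $R$ be a large power of two. From now on, let $\tau=R^2$ and $t^0=(3\tau,\dots,3\tau)$. Define
\[f(t)=W_1((1,\dots,1),t),\qquad h_j(d)=f(t^0+de_j)-f(t^0).\]

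\begin{lemma}\label{lem:formula}
For every feasible demand vector $x$ and all $d_1,\dots,d_n\in\{0,\dots,R\}$,
\[W_1\Big(x,\ t^0+\sum_jd_je_j\Big)=f(t^0)+\sum_jh_j(d_j)\pm O(n^2\log R).\]
Moreover, $h_j(R)\ge R/2$ for every $j$.
\end{lemma}
\begin{proof}
We first remove the dependence on $x$. Let $x'$ be $x$ with $x_i$ replaced by $1$, and let $\Delta(t)=W_i(x,t)-W_i(x',t)$. When all values equal $3\cdot128$, Lemma~\ref{lem:basic} gives $\Delta=O(1)$.

For $\tau'=128,256,\dots,\tau/2$ in turn, raise the values one at a time from $3\tau'$ to $6\tau'$. Then raise them one at a time to $t=t^0+\sum_jd_je_j$. Raising $t_i$ leaves $\Delta$ unchanged. By Lemma~\ref{lem:inc}, each other step changes it by $O(1)$. Hence $|\Delta(t)|=O(n\log R)$. If $i\ne1$, Lemma~\ref{lem:lip}(b) gives the same bound on $|W_1(x,t)-W_1(x',t)|$. Replacing all $n$ demands in turn yields $W_1(x,t)=f(t)\pm O(n^2\log R)$.

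Next, take $j\ne1$, an integer $d\in[0,R]$, and $s\in t^0+[0,R]^n$ with $s_j=3\tau$. Summing Lemma~\ref{lem:inc} over $R$ consecutive steps of length $d$ gives
\[f(s+de_j)-f(s)=\frac{f(s+Rde_j)-f(s)}R\pm O(1).\]
By Lemma~\ref{lem:lip}(a), replacing $s$ by $t^0$ changes the numerator by at most $40nR$. So the left side equals $h_j(d)\pm O(n)$. For $j=1$ it equals $h_1(d)=d$ exactly. Adding over the coordinates proves the formula.

Finally, take $s=t^0$ and $d=R$. Lemma~\ref{lem:basic} gives $h_j(R)\ge0.9R-O(1)\ge R/2$.
\end{proof}

\paragraph{The reduction.}
Index the classes by $j=2,\dots,n$, and let $p_{\max}$ be the largest profit. Set $m=B+n$. For a large constant $C$, let $R$ be the least power of two above $(Cnp_{\max})^3$, and let $M=\lfloor R/(4p_{\max})\rfloor$. Then the $O(n^2\log R)$ errors below total less than $M/2$.

For each option $o$ of class $j$, with size $s_o$ and profit $p_o$, find $d_o\in\{0,\dots,R\}$ with
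\[h_j(d_o)=Mp_o\pm O(1).\]
Bisection achieves this, because $h_j(0)=0$, $h_j(R)\ge R/2$, consecutive values of $h_j$ differ by at most $20$, and we can evaluate $h_j$ to within $2$.

Bidder $j$'s valuation $v_j$ offers $3\tau$ for one item, and $3\tau+d_o$ for $1+s_o$ items for each option $o$ of her class. (Options larger than $B$ are discarded.) Bidder $1$ offers $3\tau$ for one item or $u$ for all items, where $u$ is an integer with
\[u=f(t^0)+M(p^*-\tfrac12)\pm O(1).\]
We claim that the knapsack instance has a solution if and only if bidder $1$ does not sweep.

Call a profile \emph{hybrid} if bidder $1$ bids as above, each $j\ge2$ reports either $v_j$ or a single-minded bid with value in $[3\tau-1,3\tau+R+1]$, and some allocation gives everyone positive value. If bidder $1$ does not sweep in a hybrid profile, then everyone receives positive value. This is because $(n-1)(3\tau+R+1)<(1-\eps)n(3\tau-1)$.

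Suppose that a solution exists. Make each $j\ge2$ single-minded, with demand $x_j=1+s_o$ and value $t_j=3\tau+d_o-1$, where $o$ is her chosen option. If she has none, take $s_o=d_o=0$. By Lemmas~\ref{lem:formula} and~\ref{lem:lip}(a), we have $W_1>u$, so bidder $1$ does not sweep.

Now restore the bids $v_j$ one at a time. Just before $j$ switches she is served, so $P_j(x_j)\le t_j<v_j(x_j)$. After switching she therefore has positive utility and receives an item. Hence bidder $1$ does not sweep at any step, including the last.

Conversely, suppose that bidder $1$ does not sweep. For $j=2,\dots,n$ in turn, let $x_j$ be $j$'s current bundle, and make her single-minded with demand $x_j$ and value $v_j(x_j)+1$. The profile stays hybrid and she has positive utility, so bidder $1$ still does not sweep.

At the end the demands are feasible and $u\le W_1$. Each $v_j(x_j)-3\tau$ is either $0$ or $d_o$ for an option with $s_o\le x_j-1$. These options have total size at most $B$. By Lemmas~\ref{lem:formula} and~\ref{lem:lip}(a), their total profit exceeds $p^*-1$. This proves the claim, and only Lemma~\ref{lem:agree} remains.

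\begin{proof}[Proof of Lemma~\ref{lem:agree}]
We list only the bids of $i$ and $j$, since the others stay fixed. We first show that, for every integer $Z\ge W_j(c)+3$,
\begin{equation}\label{eq:grand}
\text{bidder $i$'s price for $m$ items against }\bid{0,Z}\text{ is at least }W_i(c)-2.
\end{equation}
Let $u=\lceil W_i(c)\rceil-1$ and $z=\lfloor W_j(c)\rfloor+1$. By Lemma~\ref{lem:basic}, $A_i=\bid{t_i-1,u-1}$ and $A_j=\bid{t_j+1,z+1}$ are valid bids. Consider four profiles.
\begin{enumerate}
\item At $(A_i,\bid{t_j,t_j})$, bidder $i$ strictly prefers $x_i$ items to $m$ items. By $(*)$, $j$ is served. So $j$'s price for $x_j$ items against $A_i$ is at most $t_j$.
\item At $(\bid{t_i,t_i},A_j)$, bidder $j$ strictly prefers $m$ items to every bundle in $[x_j,m-1]$. By $(*)$, she sweeps. So $i$'s price for $x_i$ items against $A_j$ is at least $t_i$.
\item At $(A_i,A_j)$, step 1 gives $j$ positive utility, so $i$ does not sweep. By step 2, every bundle in $[x_i,m-1]$ gives $i$ negative utility. So $i$ is not served, and $j$ sweeps by $(*)$. Thus $j$'s price for $m$ items against $A_i$ is at most $z+1<Z$.
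\item At $(A_i,\bid{0,Z})$, bidder $j$ therefore sweeps. Bidder $i$ receives nothing, so her price for $m$ items is at least $u-1$. This proves \eqref{eq:grand}.
\end{enumerate}
Now suppose that the lemma fails. Put $Z=\lceil W_j(c)\rceil+3$ and $U=\lceil W_i(c')\rceil+3$. Then $U<W_i(c)-2$ and $Z<W_j(c')-2$. By \eqref{eq:grand} and its counterpart for $j$ at $c'$, neither $i$ nor $j$ sweeps at $(\bid{0,U},\bid{0,Z})$. With $S$ the total value in $c$, the welfare is then at most $S-2\tau$. But $\OPT\ge Z\ge S-\tau/20$, which contradicts the approximation guarantee.
\end{proof}
This completes the proof of Theorem~\ref{thm:reduction}.
\end{proof}

\subsection{UT + FP + GV $\Longrightarrow$ Impossible}\label{sec:ut}
The previous proof examines bids close to a bidder's indifference point. A randomized mechanism can place these points at random and perform badly near them. We therefore use the two bidders' marginal conditions in an averaged form.

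\begin{theorem}[UT + FP + GV $\Longrightarrow$ impossible]\label{thm:ut}
There is a constant $c>0$ such that the following holds for all large integers $J$. Let $m\ge2^J+2$ and $\eps\le c/J^5$. Consider any distribution over deterministic truthful two-bidder protocols that is a $(1-\eps)$-approximation on all valuations with values at most $2^{4J}$. Some protocol in its support sends at least $2^J-1$ bits on some input.
\end{theorem}

For $m=2^J+2$ and $\eps=c/J^5$, an FPTAS would send only $\mathrm{poly}(J)$ bits. So this gives the negative part of Theorem~\ref{thm:tri}.

\begin{proof}
Put $L=2^J$ and $\delta=1/(2L^2)$. Let $\kappa$ be a power of two in $[c_0/(2J),c_0/J]$, where $c_0$ is a small constant chosen below. Set $\sigma=J/\kappa$ and $K=(J+1)\sigma+1$. For fixed $c_0$, the number $K$ is of order $J^3$, so a small enough $c$ ensures
\begin{equation}\label{eq:eps}
K\eps\le\kappa^2.
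\end{equation}
We change units so that values are multiples of $\delta$ in $[0,V]$, where $V=\delta L^4\ge10KL$. We also cap all menu prices at $V+\delta$. This makes them finite and preserves Fact~\ref{fact:menu}.

Call the bidders Alice and Bob. We describe an allocation by two \emph{positions}: Alice receives $x+1$ items and Bob receives $m-1-z$ items. Feasibility says exactly that $x\le z$.

\paragraph{The valuations.}
A \emph{dyadic interval} is an interval $I=[\alpha,\beta]\subseteq[0,L]$ whose length $\ell\ge1$ is a power of two dividing $\alpha$. Maxima over $I$ range over its integers. Let $F:\{0,\dots,L\}\to\delta\mathbb Z$ have increments in $[0,2K]$. Define valuations for Alice and Bob by
\begin{align*}
a_I^F(x)&=\mathbf 1[x\ge\alpha]\cdot\big(8K\ell+F(\min\{x,\beta\})-F(\alpha)\big),\\
b_I^F(z)&=\mathbf 1[z\le\beta]\cdot\big(8K\ell+F(\beta)-F(\max\{z,\alpha\})\big).
\end{align*}
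Each has a large inelastic part, followed by marginal values given by $F$ inside $I$.

\begin{lemma}\label{lem:loss}
Let $I\subseteq I'$ be dyadic intervals of lengths $\ell$ and $\ell'\le2\ell$. Let $G,H$ be functions as above, and let $D=H-G$. At the profile $(a_{I'}^H,b_I^G)$, we have $\mathbb E[\loss]\le30\kappa^2\ell$. Whenever $\loss<\ell$, both positions lie in $I'$ and
\[\loss\ \ge\ \max_I D-\min\{D(x),D(z)\}.\]
\end{lemma}
\begin{proof}
We have $8K(\ell+\ell')\le\OPT\le30K\ell$, so \eqref{eq:eps} gives the first claim. If either bidder receives zero value, then the loss is at least $4K\ell$. Otherwise $x$ is at least the left end of $I'$, and $x\le z\le\beta$, where $I=[\alpha,\beta]$. For a constant $C$, the welfare is then
\[C+H(x)-G(\max\{z,\alpha\})\le C+H(x)-G(z)\le C+\min\{D(x),D(z)\},\]
because $G$ and $H$ are nondecreasing. Any allocation with $x=z\in I$ has welfare $C+D(x)$.
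\end{proof}

\paragraph{The hard distribution.}
For a dyadic interval $I=[\alpha,\beta]$ of length at least $2$, let $\Lambda_I(x)=\max\{0,\min\{x-\alpha,\beta-x\}\}$. Draw $g_0$ and all $g_I$ independently and uniformly from $\delta\mathbb Z\cap[-\sigma,\sigma)$. Divide $[0,L]$ into cells of length $1/L$, and independently let $y$ be the midpoint of a uniformly random cell. Define
\[G(x)=(K+g_0)x+\sum_Ig_I\Lambda_I(x),\qquad H(x)=G(x)+y-|x-y|.\]
The increments of $G$ lie in $[1,2K-1]$, and those of $H$ lie in $[0,2K]$. Their difference $D$ peaks at $y$. The function $G$ is independent of $y$, and $H$ is nearly so.

\begin{lemma}\label{lem:hide}
The laws of $(H,y)$ and $(G,y)$ have total variation distance at most $\kappa$.
\end{lemma}
\begin{proof}
Fix $y$. On the integers, successive linear interpolation gives $D(x)=\gamma_0x+\sum_I\gamma_I\Lambda_I(x)$, where
\[\gamma_0=\frac{D(L)}L,\qquad\gamma_{[\alpha,\beta]}=\frac{2D(\frac{\alpha+\beta}2)-D(\alpha)-D(\beta)}{\beta-\alpha}.\]
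These coefficients are multiples of $\delta$ and have absolute value at most $1$. Also $\gamma_I=0$ unless $y\in I$. So passing from $G$ to $H$ shifts at most $J+1$ independent uniform variables. Each shift contributes at most $1/(2\sigma)$ to the distance.
\end{proof}

For $0\le j\le J$, let $I_j$ be the dyadic interval of length $2^j$ containing $y$. Put $a_j=a_{I_j}^H$ and $b_j=b_{I_j}^G$. Let $p_j$ be Alice's menu against $b_j$, and let $q_j$ be Bob's menu against $a_j$, both as functions of position. Their preferred positions in $I_j$ form the sets
\[X_j=\operatorname*{arg\,max}_{x\in I_j}\big(H(x)-p_j(x)\big),\qquad Z_j=\operatorname*{arg\,max}_{z\in I_j}\big(-G(z)-q_j(z)\big).\]
Call a set \emph{right} if all its elements exceed $y$, and \emph{left} if all are below $y$. Probabilities below are over $G$, $y$, and the mechanism's coins.

\begin{lemma}\label{lem:balance}
Each of $X_j$ and $Z_j$ is right with probability $\frac12\pm O(\kappa)$, and left with probability $\frac12\pm O(\kappa)$.
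\end{lemma}
\begin{proof}
Fix the coins, $G$, and $I_j=I=[\alpha,\beta]$, of length $\ell$. This fixes $e=p_j-G$, while $y$ remains uniform over the cell midpoints in $I$. For real $t\in I$, define
\[U(t)=\max_{x\in I}\big(-|x-t|-e(x)\big).\]
The set of maximizers at $t=y$ is $X_j$.

Between two consecutive integers, $U$ is the maximum of two lines. One has slope $+1$ and comes from positions on the right. The other has slope $-1$ and comes from positions on the left. So, except on at most one cell per unit interval, $U$ is linear on the cell of $y$, and its slope tells whether $X_j$ is right or left. Summing the increments of $U$ over the cells, each side has conditional probability
\[\frac12\pm\Big(\frac{|U(\beta)-U(\alpha)|}{2\ell}+\frac1L\Big).\]

It remains to bound $|U(\beta)-U(\alpha)|$. Let $e_*=\min_Ie$, so that $-e_*-\ell\le U\le-e_*$. Test the mechanism on $(a_I^F,b_I^G)$ with $F(x)=G(x)+\kappa x$. Alice still faces the menu $p_j$. If $\loss<\ell$, then Lemma~\ref{lem:loss} places her at some $x\in I$ with $\beta-x\le\loss/\kappa$. This $x$ maximizes $\kappa x-e(x)$ on $I$, so $e(x)\le e_*+\kappa\ell$. Therefore
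\[U(\beta)\ge-e_*-\kappa\ell-\loss/\kappa.\]
This inequality also holds when $\loss\ge\ell$. The test $F(x)=G(x)-\kappa x$ gives the same bound for $U(\alpha)$. Averaging over the coins, Lemma~\ref{lem:loss} yields $\mathbb E|U(\beta)-U(\alpha)|=O(\kappa\ell)$. Since $1/L\le\kappa$ for large $J$, the claim for $X_j$ follows.

The set $Z_j$ maximizes $-|z-y|-e(z)$ on $I_j$, now with $e=q_j+H$. It is determined by $H$, $y$, and the coins. By Lemma~\ref{lem:hide}, at a cost of $\kappa$ in probability, we may let $H$ be independent of $y$ and have the law of $G$. Repeat the argument above with the tests $(a_I^H,b_I^F)$, where $F(z)=H(z)\mp\kappa z$. In these tests Bob's utility on $I$ is $\pm\kappa z-e(z)$ plus a constant, as required.
\end{proof}

So neither bidder is biased toward the safe side of the peak. Since $x\le z$, this forces them to choose the same side, and we can pass that choice from one scale to the next.

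\begin{lemma}\label{lem:chain}
With probability $1-O(J\kappa)$, all of $X_J$ lies on the same side of $y$ as the integer nearest to $y$.
\end{lemma}
\begin{proof}
Fix $j<J$. Let $(x,z)$ be the outcome at $(a_{j+1},b_j)$, and let $(x',z')$ be the outcome at $(a_{j+1},b_{j+1})$. By Lemma~\ref{lem:loss}, if a position lies outside $I_j$, then the loss at that profile is at least the distance from $y$ to the nearer end of $I_j$. This distance is below $\kappa2^j$ with probability $O(\kappa)$. By Markov's inequality, the loss is at least $\kappa2^j$ with probability $O(\kappa)$. So all four positions lie in $I_j$ with probability $1-O(\kappa)$.

On this event, Fact~\ref{fact:menu} gives $x\in X_j$, $x'\in X_{j+1}$, and $z'\in Z_{j+1}$. It also shows that $z$ maximizes $-G-q_{j+1}$ on $I_j$. Since $z'\in I_j$, we get $z\in Z_{j+1}$ too.

Let $X$ be either $X_j$ or $X_{j+1}$. Because $x\le z$ and $x'\le z'$, the event that $X$ is right and $Z_{j+1}$ is left has probability $O(\kappa)$. By Lemma~\ref{lem:balance}, each set is neither left nor right with probability $O(\kappa)$. Hence both are right with probability at least $\frac12-O(\kappa)$. But each is right with probability at most $\frac12+O(\kappa)$. So they lie on a common side with probability $1-O(\kappa)$. A union bound along
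\[X_0,\ Z_1,\ X_1,\ Z_2,\ \dots,\ Z_J,\ X_J\]
shows that all these sets lie on a common side with probability $1-O(J\kappa)$.

Finally, consider $(a_0,b_0)$, where $I_0=[k,k+1]$. Unless Alice's position is the integer nearest to $y$, Lemma~\ref{lem:loss} gives $\loss\ge2|y-k-\frac12|$. As before, this has probability $O(\kappa)$. So the nearest integer belongs to $X_0$ with probability $1-O(\kappa)$.
\end{proof}

Choose $c_0$ so that Lemma~\ref{lem:chain} fails with probability at most $1/100$.

\paragraph{The menu records the finest noise.}
Since $I_J=[0,L]$, the menu $p=p_J$ depends only on $G$ and the coins. Put $e=p-G$. Call a position $k$ \emph{exposed} if it belongs to $X_J$ for some value of $y$. If $k$ is exposed, then by the triangle inequality,
\begin{equation}\label{eq:exposed}
e(k)\le e(k')+|k-k'|\qquad\text{for all }k'\in\{0,\dots,L\}.
\end{equation}

Let $0<k<L$. Suppose that the conclusion of Lemma~\ref{lem:chain} holds for some $y\in(k-\frac12,k)$ and some $y'\in(k,k+\frac12)$. Take maximizers $x$ at $y$ and $x'$ at $y'$. Then $x\ge k\ge x'$. Adding their optimality inequalities gives
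\[|x-y|-|x-y'|\le|x'-y|-|x'-y'|.\]
The function $t\mapsto|t-y|-|t-y'|$ is nondecreasing, and it is strictly increasing around $k$. Hence $x=x'=k$, and $k$ is exposed.

Each unexposed $k$ therefore accounts for a separate half-unit interval of values of $y$ on which the conclusion fails. So the expected number of unexposed $k\in(0,L)$ is at most $L/50$. By Markov's inequality and averaging, we can fix the coins so that this number is at most $L/25$ with probability at least $1/2$ over $G$. Call such a $G$ \emph{good}.

For good $G$, there are at least $L/2-2L/25-2\ge L/4$ odd positions $k$ with $k-1$, $k$, and $k+1$ all exposed. For odd $k$ we have $2G(k)-G(k-1)-G(k+1)=2g_{[k-1,k+1]}$, since every other term of $G$ is linear on $[k-1,k+1]$. So \eqref{eq:exposed} gives, at each of these positions,
\begin{equation}\label{eq:predict}
g_{[k-1,k+1]}=p(k)-\frac{p(k-1)+p(k+1)}2\pm1.
\end{equation}

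\paragraph{The transcript records the menu.}
Let Alice bid just below her own menu. That is, for each bundle with $p>0$, let $\hat p$ be the largest multiple of $\delta$ strictly below $p$, and elsewhere let $\hat p=0$. This is a valid valuation, and $\hat p\ge p-\delta$. Against $b_J$, it receives a bundle of price $0$ and value $0$. Let $T(G)$ be the transcript on $(\hat p,b_J)$.

Suppose that $T(G)=T(G')$, and let $p'$ and $b_J'$ correspond to $G'$. The common bundle has price $0$ in both menus. By the product property, $(\hat p,b_J')$ has the same transcript, so Alice's utility there is $0$. Hence $\hat p\le p'$ everywhere. Symmetrically $\hat p'\le p$, so $|p-p'|\le\delta$ everywhere.

By \eqref{eq:predict}, each transcript thus prescribes an interval of length $4$ for each of the $L/2$ independent variables $g_{[k-1,k+1]}$. A good $G$ with that transcript has at least $L/4$ of these variables in their intervals. For large $J$, this has probability at most
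\[2^{L/2}(3/\sigma)^{L/4}\le2^{-L}.\]
Good functions have total probability at least $1/2$. So the protocol has at least $2^{L-1}$ transcripts, and it sends at least $L-1$ bits on some input.
\end{proof}

\section{Feasibility of Each Pair of Properties}
\subsection{UT + FP}
For single-minded bidders, there is a deterministic truthful FPTAS~\cite{BKV05}.

\subsection{FP + GV}
For general valuations accessed by value queries, there is an FPTAS that is truthful in expectation~\cite{DD09}. By Theorem~\ref{thm:ut}, this incentive guarantee cannot be strengthened to UT.

\subsection{UT + GV}
VCG satisfies both properties, and V\"ocking's scheme~\cite{Voc12} does so efficiently for fixed $\eps$. To compare with Theorem~\ref{thm:ut} in the same cost model, we give a two-bidder variant with an explicit worst-case bound. Its ingredients are known: a preference for round quantities~\cite{DD09}, a separate VCG objective for each bidder~\cite{Voc12}, and random rounding of the scale~\cite{GH03,Voc12}.

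Let $r\ge5$ and $m\ge2$ be integers, and let $h=\lceil\log_2m\rceil$. Let $2^{\nu(k)}$ be the largest power of two dividing $k$. Give the allocation $(0,0)$ cost $0$, and give $(m,0)$ and $(0,m)$ cost $1$. For $0<k<m$, give the split $(k,m-k)$ cost $3-\nu(k)/h$, which lies in $(2,3]$. Let $A(f)$ maximize welfare minus $f$ times cost over these allocations, with ties broken in a fixed order.

\begin{center}
\fbox{\parbox{0.9\textwidth}{\textbf{Mechanism 1.}
\begin{enumerate}
\item Draw $u$ uniformly from $\{0,\dots,r-1\}$.
\item For each bidder $i$, let $f_i$ be the largest number of the form $r^{u+rk}$, with $k\in\mathbb Z$, that is at most $\max\{v_i(m),1\}$.
\item Give bidder $i$ her bundle in $A(f_j)$, where $j$ is the other bidder. Charge her $f_j$ times the cost of $A(f_j)$, minus $j$'s value in $A(f_j)$, plus $\max\{0,v_j(m)-f_j\}$.
\end{enumerate}}}
\end{center}

\begin{theorem}\label{thm:upper}
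Mechanism 1 is a universally truthful $(1-5/r)$-approximation. On values at most $V$, it needs $O(r^r\log^2m\cdot\log(mV))$ bits of communication in the worst case.
\end{theorem}
\begin{proof}
\emph{Truthfulness.} Bidder $i$ cannot affect $f_j$. Up to a term independent of her report, her value minus her payment is the objective that $A(f_j)$ maximizes.

\emph{Feasibility.} If $f_1=f_2$, both bundles come from one allocation. If $f_1>f_2$, then $v_2(m)<f_1$. Under $f_1$, the allocation $(0,m)$ is worse than $(0,0)$, and every split is worse than $(m,0)$. So bidder $2$ receives nothing. The remaining case is symmetric.

\emph{Welfare.} Assume that $v_1(m)\ge v_2(m)$ and $v_1(m)\ge1$, since the all-zero input is trivial. With probability $1-1/r$, we have $f_2\le f_1\le v_1(m)/r\le\OPT/r$. The allocation $A(f_2)$ has welfare at least $\OPT-3f_2$. If $f_1>f_2$, we also lose bidder $2$'s value, which is below $f_1$. The expected welfare is thus at least $(1-1/r)(1-4/r)\OPT$.

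\emph{Communication.} Suppose that $(k,m-k)$ is an optimal split under $f_2$. Moving to $k^+=\min\{k+2^{\nu(k)},m\}$ lowers the cost by at least $1/h$ and does not hurt bidder $1$. Hence $v_2(m-k)-v_2(m-k^+)\ge f_2/h$. For each value of $\nu(k)$, the intervals $[k,k^+]$ are disjoint. Since $v_2(m)<r^rf_2$, at most $h^2r^r$ values of $k$ satisfy this inequality in total.

Bidder $2$ sends these values of $k$, the numbers $v_2(m-k)$, and $v_2(m)$. Bidder $1$ then computes $A(f_2)$ and announces her bundle. The other direction is the same, using $k-2^{\nu(k)}$ in place of $k^+$.
\end{proof}

Taking $r=\lceil5/\eps\rceil$ completes the proof of Theorem~\ref{thm:tri}.

\section{Summary and Future Directions}
We have shown that multi-unit auctions have no deterministic truthful FPTAS for two-minded bidders unless $\mathsf P=\mathsf{NP}$, and no universally truthful FPTAS for general valuations. In both proofs, the incentive constraints of two bidders turn a modest approximation guarantee into very precise prices.

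Three questions remain. First, can a universally truthful scheme for general valuations be fully polynomial in \emph{expected} time? Our hard input for Alice depends on the coins, so Theorem~\ref{thm:ut} does not exclude this. Second, is there a universally truthful FPTAS for two-minded bidders? Third, the logarithm of the two-bidder communication cost grows at least like $\eps^{-1/5}$ and, apart from the dependence on $m$ and $V$, at most like $\eps^{-1}\log(1/\eps)$. What is the right exponent?

\end{document}
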